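\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\FF}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\bz}{\mathbf z}
\newcommand{\ba}{\mathbf a}
\newcommand{\one}{\mathbf 1}
\newcommand{\ud}{\overline{\mathrm d}}
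\newcommand{\ld}{\underline{\mathrm d}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\UT}{\mathrm{UT}}
\newcommand{\GL}{\mathrm{GL}}

\title[Infinite sumsets with many summands]{The density threshold for unrestricted infinite sumsets with many summands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how dense a set $A\subset\N$ has to be in order to contain the $k$-fold sumset $B+\dots+B$ of an infinite set $B$, with repeated summands allowed. For every $k$ some density below $1$ suffices, which answers a question of Kra, Moreira, Richter and Robertson. Our main result is that, as $k\to\infty$, the threshold equals
\[
1-\exp\big(-k/(\log k)^{\Theta(1)}\big).
\]
This holds for upper and for lower density, with or without a shift. Both bounds come from counting the products that arise when rational numbers are lifted to a noncommutative group.
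\end{abstract}

\maketitle

\section{Introduction}

We begin with the density finite sums theorem of Kra, Moreira, Richter and Robertson. Its case $k=2$, proved earlier in \cite{KMRR-BB}, settled a conjecture of Erd\H{o}s.

\begin{theorem}[{\cite{KMRR-FS}}]\label{t:KMRR}
Let $A\subset\N$ have positive upper Banach density and let $k\in\N$. There are an infinite set $B\subset\N$ and an integer $t\ge0$ such that $A-t$ contains every sum of at most $k$ distinct elements of $B$.
\end{theorem}

Our subject is the full sumset
\[
B^{+k}=\{b_1+\dots+b_k\colon b_1,\dots,b_k\in B\},
\]
in which summands may repeat. Already for $k=2$, upper Banach density $1$ does not force such a sumset. The appropriate notions of size are the upper and lower densities
\[
\ud(A)=\limsup_{N\to\infty}\frac{|A\cap[1,N]|}{N},\qquad
\ld(A)=\liminf_{N\to\infty}\frac{|A\cap[1,N]|}{N},
\]
whose common value, when they agree, is the natural density of $A$. For two summands the thresholds are known exactly. Kousek and Radi\'c \cite{KR} found them for $B+B$, and Kousek extended their result as follows.

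\begin{theorem}[{\cite{Kou}}]\label{t:Kou}
Let $\ell,m\in\N$ and $A\subset\N$, and put $\delta=\min\{2(1-\ld(A)),\,(2+m/\ell)(1-\ud(A))\}$. If $\delta<1$, then $A$ contains a shift of $\{mb_1+\ell b_2\colon b_1,b_2\in B,\ b_1\le b_2\}$ for some infinite $B\subset\N$. If $\delta<1/(\ell+m)$, no shift is needed. All four of the resulting density bounds are optimal.
\end{theorem}

In \cite[Section 3.2]{KMRR-P}, Kra, Moreira, Richter and Robertson asked whether any density assumption forces a sumset $B+B+B$. We know of no published answer; in particular, the question is not among the problems of \cite{KMRR-P} settled by Li and Su \cite{LS}. We answer it for any number of summands and determine how the threshold behaves as that number grows. Our two main results are the following.

\begin{theorem}\label{t:positive}
Let $k\ge2$ and $A\subset\N$. If $\ud(A)>1-2^{1-k}/k^2$, then $B^{+k}\subset A$ for some infinite $B\subset\N$. If $k$ is sufficiently large, the same conclusion holds as soon as
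\[
\ud(A)>1-\exp\big(-k/(\log k)^{1/5}\big).
\]
\end{theorem}

\begin{theorem}\label{t:negative}
For every sufficiently large $k$ there is a set $A\subset\N$ whose natural density exists and exceeds
\[
1-\exp\big(-k/(\log k)^{25}\big),
\]
such that $B^{+k}+t\not\subset A$ for every infinite $B\subset\N$ and every $t\in\Z$.
\end{theorem}

Thus the threshold is $1-\exp(-k/(\log k)^{\Theta(1)})$, whichever of the densities is used and whether or not a shift is allowed. We do not determine the power of the logarithm.

\begin{remark}
The examples in \cite{KR,Kou} exploit the fact that $B^{+k}$ contains points close to $b,2b,\dots,kb$ for large $b\in B$. This might suggest a threshold polynomially close to $1$, since any set of lower density above $1-1/k^2$ contains $\{x,2x,\dots,kx\}$ for a positive proportion of $x$. Theorem~\ref{t:negative} shows that an obstruction of a different nature dominates.
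\end{remark}

Theorem~\ref{t:positive} is deduced from a general criterion. Fix $k\ge2$. A \emph{chain} is a sequence of positive integers $\bz=(z_0<z_1<\dots<z_r)$ with $r\ge0$ and $z_r=k$. The pairs $(z_{l-1},z_l)$ are its \emph{steps}. For $B\subset\N$ put
\[
\bz[B]=\{z_0b_0+(z_1-z_0)b_1+\dots+(z_r-z_{r-1})b_r\colon b_l\in B,\ b_0>b_1>\dots>b_r\}.
\]
There are $2^{k-1}$ chains, and $B^{+k}$ is the union of the corresponding sets $\bz[B]$.

Let $\cR=\{z'/z\colon 1\le z<z'\le k\}$, where $z,z'$ are integers. Let $F$ be the free group on the primes $p\le k$, and let $s\colon F\to\Q_{>0}$ be the homomorphism sending each generator to the prime it names. A \emph{lift} is a map $\gamma\colon\cR\to F$ with $s(\gamma(\rho))=\rho$ for all $\rho$. The \emph{product} of a chain is
\begin{equation}\label{e:product}
\gamma(\bz)=\gamma(z_1/z_0)\,\gamma(z_2/z_1)\cdots\gamma(z_r/z_{r-1}).
\end{equation}

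\begin{theorem}\label{t:criterion}
Let $\cC$ be a family of chains and $\gamma$ a lift, and put $N_j=|\{\gamma(\bz)\colon\bz\in\cC,\ z_0=j\}|$. For $A\subset\N$ let
\[
\delta=\liminf_{M\to\infty}\ \sum_{j=1}^k N_j\,\frac{|\{1,\dots,jM\}\setminus A|}{jM}.
\]
If $\delta<1$, there are an infinite set $B\subset\N$ and $t\in\{0,\dots,k-1\}$ such that $\bz[B]+t\subset A$ for all $\bz\in\cC$. If $\delta<1/k$, one can take $t=0$.
\end{theorem}

For $k=\ell+m$ and $\cC=\{(\ell,\ell+m),(\ell+m)\}$, this gives all four sharp bounds of Theorem~\ref{t:Kou}. For the family of all chains it shows that $\ld(A)>1-2^{1-k}$ forces a shift of $B^{+k}$. The better bound in Theorem~\ref{t:positive} comes from a lift with subexponentially many products.

The group appears for the following reason. The structure of $A$ may be preserved by dilations, and then two steps with the same ratio cannot be treated independently. Moreover, the dilations may act on this structure through maps that do not commute. In Section~\ref{s:examples} we build sets for which they act through a prescribed finite group, and we find a group in which \emph{every} lift has almost exponentially many products. This proves Theorem~\ref{t:negative}.

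Section~\ref{s:translation} reduces Theorems~\ref{t:positive} and~\ref{t:criterion} to a dynamical statement, which is proved in Sections~\ref{s:setup} and~\ref{s:dynamical}. That proof builds on several earlier ideas. Progressive measures, and the way in which Host--Kra theory is combined with Szemer\'edi's theorem to verify progressiveness, come from \cite{KMRR-FS}. Building $B$ directly from such a measure follows Hern\'andez \cite{Her}, and nilfactors of unbounded step are used in \cite{HKR}. Encoding several dilates of $A$ in a product system is taken from \cite{KR,Kou}. Our measure itself is different: it is obtained by amalgamation over the free group. We use no result of \cite{Her}. Indeed, our examples show that the main theorem of that paper needs an additional hypothesis when there are three or more variables; see Remark~\ref{r:Her}. For related work on $B+B$ in other groups and in colourings, see \cite{CKMR,Kou2,Hua}.

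\section{Translation to dynamics}\label{s:translation}

\subsection{Progressive measures}

A \emph{topological system} $(Y,S)$ is a compact metric space with a homeomorphism. If $\sigma$ is a measure on a product $Y^V$, we write $\sigma_v$ for its marginal at $v\in V$. The dynamical result behind Theorem~\ref{t:criterion} is the following.

\begin{theorem}\label{t:dynamical}
Let $(Y,S)$ be a topological system, $\ba\in Y$, and $\Delta\colon Y\to\mathbb R$ continuous. Let $\gamma$ be a lift and $V\subset F$ a finite set containing the identity $1$. Then there are $Q\in\N$ with $Qs(v)\in\N$ for all $v\in V$, an $S$-invariant probability measure $\nu$ on $Y$, and a probability measure $\sigma$ on $Y^V$ with the following properties.
\begin{enumerate}[(i)]
\item $\int\Delta\,d\nu\le\liminf_{M\to\infty}\frac1M\sum_{n=1}^M\Delta(S^n\ba)$.
\item For $v\in V$ and $R=Qs(v)$ we have $\frac1R\sum_{i=0}^{R-1}S^i\sigma_v=\nu$.
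\item Let $U_v\subset Y$, $v\in V$, be clopen sets with $\sigma(\prod_vU_v)>0$. Then there are infinitely many $b\in Q\N$ such that $S^b\ba\in U_1$ and $\sigma(\prod_vU_v^b)>0$, where
\[
U_v^b=U_v\cap\bigcap_{\rho\in\cR\colon v\gamma(\rho)\in V}S^{-(\rho-1)s(v)b}\,U_{v\gamma(\rho)}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}[Proof that Theorem~\ref{t:dynamical} implies Theorem~\ref{t:criterion}]
Let $T$ be the shift on $X=\{0,1\}^\Z$, given by $(Tx)(n)=x(n+1)$. Put $Y=X^k$, $S=T\times T^2\times\dots\times T^k$, $\ba=(\one_A,\dots,\one_A)$, and
\[
\Delta(y)=\sum_{j=1}^k\frac{N_j}{j}\sum_{t=0}^{j-1}\big(1-y_j(t)\big).
\]
Let $V$ consist of $1$ and of all initial partial products in \eqref{e:product}, for $\bz\in\cC$. Apply Theorem~\ref{t:dynamical}. By (i), $\int\Delta\,d\nu\le\delta$.

Call $v\in V$ \emph{terminal} if $v=\gamma(\bz)$ for some $\bz\in\cC$. In this case $j(v):=k/s(v)=z_0$, so exactly $N_j$ terminal elements have $j(v)=j$. For such a $v$ we have $R=Qs(v)=kQ/j$, and (ii) gives
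\[
\frac1{kQ}\sum_{t=0}^{kQ-1}\sigma_v\{y_j(t)=0\}
=\frac1j\sum_{t=0}^{j-1}\frac1R\sum_{i=0}^{R-1}\sigma_v\{y_j(t+ji)=0\}
=\frac1j\sum_{t=0}^{j-1}\nu\{y_j(t)=0\}.
\]
Hence the average over $0\le t<kQ$ of $\sum_{v\text{ terminal}}\sigma_v\{y_{j(v)}(t)=0\}$ is at most $\delta$. If $\delta<1$, this sum is less than $1$ for some $t$. If $\delta<1/k$, it is less than $1$ for some $t$ divisible by $k$. Fix such a $t$. Put $U_v^{(0)}=\{y\colon y_{j(v)}(t)=1\}$ for terminal $v$, and $U_v^{(0)}=Y$ otherwise. Then $\sigma(\prod_vU_v^{(0)})>0$.

Repeated use of (iii) gives $b_1<b_2<\cdots$ and decreasing clopen sets $U_v^{(i)}=(U_v^{(i-1)})^{b_i}$ such that $S^{b_i}\ba\in U_1^{(i-1)}$ for all $i$. Take $\bz\in\cC$, with partial products $v_0=1,v_1,\dots,v_r$, and take indices $i_0>\dots>i_r$. Since $s(v_l)=z_l/z_0$, for $1\le l\le r$ we have
\[
S^{(z_l-z_{l-1})b_{i_l}/z_0}\,U_{v_{l-1}}^{(i_{l-1}-1)}\subset S^{(z_l-z_{l-1})b_{i_l}/z_0}\,U_{v_{l-1}}^{(i_l)}\subset U_{v_l}^{(i_l-1)}.
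\]
Starting from $S^{b_{i_0}}\ba\in U_{v_0}^{(i_0-1)}$, we obtain $S^{n/z_0}\ba\in U^{(0)}_{v_r}$, where $n=z_0b_{i_0}+\sum_l(z_l-z_{l-1})b_{i_l}$. In the coordinate $z_0$ this says that $n+t\in A$. So $B=\{b_1,b_2,\dots\}$ satisfies $\bz[B]+t\subset A$. The coefficients of each pattern add up to $k$, so replacing $B$ by $B+\lfloor t/k\rfloor$ reduces $t$ modulo $k$.
\end{proof}

\subsection{A lift with few products}

The following construction is a quantitative Rokhlin lemma for the action of the small primes on the multiplicative real line. We implement it by min-wise hashing \cite{Bro}.

\begin{proposition}\label{p:few}
For large $k$ there is a lift $\gamma$ such that, for each $j$, the chains with $z_0=j$ have at most $\exp\big(O(k\log\log k/(\log k)^{1/4})\big)$ distinct products.
\end{proposition}

\begin{proof}
Put $D=\lfloor\frac12(\log k)^{1/4}\rfloor$ and
\[
\cB=\Big\{\prod_{p\le D}p^{e_p}\colon 0\le e_p<D^3\Big\}.
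\]
Since $\prod_{p\le D}p\le4^D$, every element of $d\cB$ with $d\le D$ is at most $D4^{D^4}\le k^{1/10}$. Define the \emph{cell} of $y>0$ to be $\lfloor k^{1/5}\log y\rfloor$. For fixed $x$, the numbers $\lambda x$ with $\lambda\in\N$, $\lambda\le k^{1/10}$, lie in distinct cells. Give the cells independent labels, uniformly distributed in $[0,1]$. For $1\le x\le k$, let $\mu(x)$ be the element $\lambda\in\cB$ for which the cell of $\lambda x$ has the smallest label.

For every $y$ in the image of $s$, fix $[y]\in F$ with $s([y])=y$. Put
\[
\pi(x)=[\mu(x)]^{-1}[\mu(x)x],\qquad
\gamma(x'/x)=\pi(x)^{-1}\pi(x')\quad\text{for coprime }x<x'\le k.
\]
Then $\gamma$ is a lift. Call a pair $z<z'\le k$ \emph{good} if $\gamma(z'/z)=\pi(z)^{-1}\pi(z')$.

Suppose $z'-z\le D$. Write $z=dx$ and $z'=dx'$ with $d=\gcd(z,z')\le D$, and consider two conditions.
\begin{enumerate}[(a)]
\item For every $\lambda\in\cB\cup d\cB$, the numbers $\lambda x$ and $\lambda x'$ lie in the same cell.
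\item The element $\lambda\in\cB\cup d\cB$ for which the cell of $\lambda x$ has the smallest label belongs to $\cB\cap d\cB$.
\end{enumerate}
If both hold, then $\mu(x)=\mu(x')=d\mu(z)=d\mu(z')$. Therefore
\[
\pi(z)^{-1}\pi(z')=[\mu(x)x]^{-1}[\mu(x')x']=\pi(x)^{-1}\pi(x'),
\]
and the pair is good.

For fixed $d$ and $\lambda$, the cell of $\lambda y/d$ changes at most $k^{1/5}\log k+1$ times as $y$ runs over $[1,k]$. Each change affects at most $D^2$ pairs. So (a) fails for at most $k^{1/2}$ pairs in all. For each pair, (b) fails with probability $|\cB\,\triangle\,d\cB|/|\cB\cup d\cB|\le2D^{-3}\log_2D$. There are at most $kD$ pairs under consideration. Hence we can fix the labels so that at most $k/D$ pairs with $z'-z\le D$ fail to be good.

A chain has at most $k/D$ steps longer than $D$, so at most $2k/D$ of its steps are not good. In the identity
\[
\gamma(\bz)=\pi(z_0)^{-1}\Big(\prod_{l=1}^r\pi(z_{l-1})\gamma(z_l/z_{l-1})\pi(z_l)^{-1}\Big)\pi(k),
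\]
the good steps contribute trivially. The other steps are determined by their set of left endpoints and their set of right endpoints. So for given $z_0$ there are at most $\big(\sum_{i\le2k/D}\binom ki\big)^2=\exp(O(kD^{-1}\log D))$ products.
\end{proof}

\begin{proof}[Proof that Theorem~\ref{t:criterion} implies Theorem~\ref{t:positive}]
Let $\cC$ consist of all chains. Choosing $M$ so that $kM$ is close to a scale at which $\ud(A)$ is attained, we see that $\delta\le k(1-\ud(A))\sum_jN_j$. So it suffices that $k^2(1-\ud(A))\sum_jN_j<1$. Every lift has $\sum_jN_j\le2^{k-1}$, which gives the first assertion. The lift of Proposition~\ref{p:few} gives the second.
\end{proof}

\section{The ergodic theory setup}\label{s:setup}

\subsection{An overview}

Property (iii) of Theorem~\ref{t:dynamical} concerns a multiple correlation sequence for the transformation $\prod_vS^{s(v)}$, in which all steps of ratio $\rho$ move at the same speed $\rho-1$. Such steps have to be grouped together. What matters is then the nilfactor of the \emph{joint} distribution of their starting points, and this can be larger than the join of the individual nilfactors.

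We deal with this in two ways. We work over a universal nilsystem, so that no ergodic joining can create a new nilfactor. We also choose $\sigma$ so that, for each $\rho$, the starting points and the endpoints of the steps of ratio $\rho$ have the same joint distribution up to a dilation. The second requirement can be met because $F$ is free.

\subsection{The universal nilsystem}

A \emph{basic nilsequence} is a sequence $n\mapsto f(R^nz)$, where $R$ is a translation on a compact nilmanifold, $z$ is a point and $f$ is continuous. Let $\cA\subset\ell^\infty(\Z)$ be the uniform closure of the basic nilsequences of all steps. We recall some standard facts, for which see \cite[Chapter 11]{HK18}. Nilsystems are distal, and orbit closures in them are minimal and uniquely ergodic. The space $\cA$ is a shift-invariant $C^*$-algebra containing the periodic sequences. For $q\in\N$, it is closed under passing from $\varphi(n)$ to $\varphi(qn)$, and to the sequence equal to $\varphi(n/q)$ on $q\Z$ and to $0$ elsewhere.

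Let $\cN$ be the Gelfand spectrum of $\cA$. It is a compactification of $\Z$, and we identify $\cA$ with $C(\cN)$. The map $\xi\mapsto\xi+1$ is minimal and uniquely ergodic; call its invariant measure $m$. The closure $\cN_q$ of $q\Z$ is clopen, and its translates by $0,\dots,q-1$ partition $\cN$. If $\rho\in\Q_{>0}$ and $q,\rho q\in\N$, then multiplication by $\rho$ extends to a homeomorphism $\cN_q\to\cN_{\rho q}$, which respects the normalised restrictions of $m$.

The space $\cN$ is not metrisable. All measures are Radon probability measures, which we regard as defined on the Baire sets.

A bounded sequence is \emph{null} if the averages of its modulus tend to zero along every sequence of intervals whose lengths tend to infinity. We need three published results. Each involves only finitely many functions, so separability plays no role in them.
\begin{enumerate}[(F1)]
\item \cite{Lei05}. Let $\varphi_1,\dots,\varphi_r\in\cA$, and let $L_1,\dots,L_r\colon\Z^2\to\Z$ be linear. The averages of $\prod_i\varphi_i\circ L_i$ converge along all F\o lner sequences in $\Z^2$, to the same limit.
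\item \cite{Lei15}. Let $(\Omega,\theta,\tau)$ be an invertible probability preserving system, $f_0,\dots,f_r$ indicator functions, and $h_0,\dots,h_r$ integers. Then $n\mapsto\int\prod_if_i\circ\tau^{h_in}\,d\theta$ is the sum of an element of $\cA$ and a null sequence.
\item \cite{HK05}, \cite[Section 4]{BHK}. Suppose that the system is ergodic, the $h_i$ are distinct and the $f_i$ are bounded. If some $f_i$ is orthogonal to every factor that is a nilsystem, then this correlation sequence is null.
\end{enumerate}

\begin{lemma}\label{l:universal}
Let $(\Omega,\theta,\tau)$ be an ergodic system with a factor map $\xi\colon\Omega\to\cN$. Let $h_0,\dots,h_r$ be distinct integers and $f_0,\dots,f_r\in L^\infty(\theta)$. Replacing each $f_i$ by $\E(f_i\mid\cN)$ changes $\int\prod_if_i\circ\tau^{h_in}\,d\theta$ by a null sequence.
\end{lemma}

\begin{proof}
By (F3), it suffices to show that any factor map $\psi$ from $\Omega$ to a nilsystem $(Z,R)$ is a function of $\xi$. The support of the joint distribution of $(\xi,\psi)$ projects onto $\cN$, so it contains a point $(0,z)$. The map $n\mapsto R^nz$ extends to a continuous equivariant map $\varphi\colon\cN\to Z$. The distribution of $(\varphi(\xi),\psi)$ is an ergodic measure on the distal metric system $(Z\times Z,R\times R)$, so its support is minimal. That support contains $(z,z)$, and therefore lies in the diagonal. Thus $\psi=\varphi(\xi)$ almost surely.
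\end{proof}

\subsection{Joinings indexed by the free group}

Fix a topological system $(Y,S)$. A \emph{level} for a finite set $U\subset F$ is an integer $q\in\N$ such that $qs(g)\in\N$ for all $g\in U$. For such $q$, define a homeomorphism of $\cN_q\times Y^U$ by
\[
\tau_q(\xi,y)=\big(\xi+q,\ (S^{qs(g)}y_g)_{g\in U}\big).
\]

\begin{definition}
A \emph{$U$-law at level $q$} is an ergodic $\tau_q$-invariant measure on $\cN_q\times Y^U$.
\end{definition}

The first marginal of a law is the normalised restriction of $m$ to $\cN_q$. If $q\mid q'$, then $\cN_q\times Y^U$ is a cyclic tower of height $q'/q$ over $\cN_{q'}\times Y^U$. Hence conditioning on $\xi\in\cN_{q'}$ is a bijection between the $U$-laws at the two levels, and its inverse averages over the tower. We identify laws that correspond in this way, and write $\theta^q$ for the representative of $\theta$ at level $q$. Conditional expectations with respect to $\xi$ do not depend on the level.

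A $U$-law has a \emph{marginal} on each subset of $U$, which is again a law. For $h\in F$ and sufficiently divisible $q$, the map
\begin{equation}\label{e:translate}
(\xi,y)\longmapsto(\xi/s(h),y'),\qquad y'_{gh}=y_g\quad(g\in U),
\end{equation}
conjugates $\tau_q$ on $\cN_q\times Y^U$ to $\tau_{q/s(h)}$ on $\cN_{q/s(h)}\times Y^{Uh}$. It therefore sends a $U$-law $\theta$ to a $Uh$-law, which we denote by $\theta\cdot h$. This is a right action of $F$, and it is compatible with taking marginals.

\begin{lemma}\label{l:amalgam}
If a $U_1$-law $\theta_1$ and a $U_2$-law $\theta_2$ have the same marginal on $U_1\cap U_2$, then they are the marginals of some $(U_1\cup U_2)$-law.
\end{lemma}

\begin{proof}
Work at a common level $q$. Since $Y$ is compact and metric, under $\theta_2$ the coordinates in $U_2\setminus U_1$ have a regular conditional distribution given $\xi$ and the coordinates in $U_1\cap U_2$. Extending $\theta_1$ by this kernel gives a $\tau_q$-invariant measure with marginals $\theta_1$ and $\theta_2$. The invariant measures with these marginals thus form a nonempty compact convex set. Because $\theta_1$ and $\theta_2$ are ergodic, this set is a face of the set of all invariant measures. Any of its extreme points is the required law.
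\end{proof}

\begin{proposition}\label{p:invariant}
Let $\lambda$ be a $\{1\}$-law. There are $U$-laws $\theta_U$, for all finite $U\subset F$, which are consistent under taking marginals and satisfy $\theta_{\{1\}}=\lambda$ and $\theta_{Uh}=\theta_U\cdot h$ for all $U$ and $h$.
\end{proposition}

\begin{proof}
Consider the tree with vertex set $F$ and edges $\{g,pg\}$, where $p$ is a generator. Right multiplication acts freely on its vertices and on its edges. Let $D_n(g)$ be the ball of radius $n$ about $g$. For an edge $\epsilon=\{g,g'\}$, put $D_n(\epsilon)=D_n(g)\cup D_n(g')$.

By induction on $n$, we construct $D_n(g)$-laws $\theta_{n,g}$ such that $\theta_{n,gh}=\theta_{n,g}\cdot h$, and such that $\theta_{n,g}$ and $\theta_{n,g'}$ agree on $D_n(g)\cap D_n(g')$ whenever $g$ and $g'$ are adjacent. For $n=0$, take $\theta_{0,g}=\lambda\cdot g$.

Suppose the laws $\theta_{n,g}$ are given. For each edge $\epsilon=\{1,p\}$, Lemma~\ref{l:amalgam} gives a $D_n(\epsilon)$-law $\theta_{n,\epsilon}$ extending $\theta_{n,1}$ and $\theta_{n,p}$. Translation defines $\theta_{n,\epsilon}$ for all other edges. The sets $D_n(\epsilon)$ with $1\in\epsilon$ have union $D_{n+1}(1)$. Any two of them intersect exactly in $D_n(1)$, where the corresponding laws all equal $\theta_{n,1}$. Repeated use of Lemma~\ref{l:amalgam} gives a common extension $\theta_{n+1,1}$. Put $\theta_{n+1,g}=\theta_{n+1,1}\cdot g$. For an edge $\epsilon=\{g,g'\}$ we have $D_{n+1}(g)\cap D_{n+1}(g')=D_n(\epsilon)$, and both laws have the marginal $\theta_{n,\epsilon}$ there. This completes the induction.

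By construction, $\theta_{n+1,g}$ extends $\theta_{n,g'}$ whenever $g'$ is equal or adjacent to $g$. So the marginal of $\theta_{n,g}$ on $U$ does not depend on $(n,g)$, as long as $U\subset D_n(g)$. Let $\theta_U$ be this marginal.
\end{proof}

\section{Proof of the dynamical theorem}\label{s:dynamical}

\begin{proof}[Proof of Theorem~\ref{t:dynamical}]
\emph{Choice of the measures.} Let $\Omega\subset\cN\times Y$ be the set of cluster points of the sequence $(n,S^n\ba)$, $n\in\N$. Every cluster point of the empirical measures of this sequence is a $\tau_1$-invariant measure on $\Omega$. Among the invariant measures on $\Omega$, the integral of $\Delta(y)$ attains its minimum at an extreme point $\lambda$, which is a $\{1\}$-law. Let $\nu$ be its marginal on $Y$. Then (i) holds.

By the ergodic theorem and the definition of $\Omega$, for each $\Psi\in C(\cN\times Y)$ there are intervals $I_1,I_2,\ldots\subset\N$ with $|I_l|\to\infty$ such that
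\begin{equation}\label{e:generic}
\lim_{l\to\infty}\frac1{|I_l|}\sum_{b\in I_l}\Psi(b,S^b\ba)=\int\Psi\,d\lambda.
\end{equation}

Let $\theta=\theta_V$ be given by Proposition~\ref{p:invariant}. Let $q$ be a level for $V$ and put $Q=k!\,q$, so that $\rho Q\in q\N$ for all $\rho\in\cR$. Let $\sigma$ be the marginal of $\theta^Q$ on $Y^V$. Since $\theta_{\{v\}}=\lambda\cdot v$, the measure $\sigma_v$ is the marginal on $Y$ of $\lambda^{Qs(v)}$. This gives (ii).

\smallskip
\emph{Reduction to $\cN$.} Let the sets $U_v$ be as in (iii). For $\rho\in\cR$ put $V_\rho=\{v\in V\colon v\gamma(\rho)\in V\}$. On $\cN_q\times Y^V$ define
\[
f_1(\xi,y)=\one_{\cN_Q}(\xi)\prod_{v\in V}\one_{U_v}(y_v),\qquad
f_\rho(\xi,y)=\prod_{v\in V_\rho}\one_{U_{v\gamma(\rho)}}(y_v)\quad(\rho\in\cR).
\]
From now on, products over $\rho$ range over $\cR\cup\{1\}$. For $b\in Q\Z$ put
\[
c(b)=\int\prod_\rho f_\rho\circ\tau_q^{(\rho-1)b/q}\,d\theta^q=\frac qQ\,\sigma\Big(\prod_vU_v^b\Big),
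\]
and put $c(b)=0$ for all other $b\in\Z$. By (F2), $c$ differs by a null sequence from some $\varphi\in\cA$. Since $0\le c\le1$ and $m$ has full support, $0\le\varphi\le1$.

Let $G_\rho=\E(f_\rho\mid\xi)$, and write $H=G_1$, extended by zero to $\cN$. Then $H$ vanishes off $\cN_Q$, and $\alpha:=\int H\,dm$ is positive. As $\theta_{\{1\}}=\lambda$, we have $\E_\lambda(\one_{U_1}\mid\xi)\ge H$. So \eqref{e:generic}, applied to $\Psi(\xi,y)=\varphi(\xi)\one_{U_1}(y)$, yields
\[
\lim_{l\to\infty}\frac1{|I_l|}\sum_{b\in I_l}\one_{U_1}(S^b\ba)\,c(b)=\int\varphi\;\E_\lambda(\one_{U_1}\mid\xi)\,dm\ge\int H\varphi\,dm.
\]
It remains to prove that $\int H\varphi\,dm>0$.

Here we use the invariance $\theta_{V_\rho\gamma(\rho)}=\theta_{V_\rho}\cdot\gamma(\rho)$. By \eqref{e:translate}, for $\rho\in\cR$ and almost every $\xi\in\cN_Q$,
\begin{equation}\label{e:key}
G_\rho(\rho\xi)=\E\Big(\prod_{v\in V_\rho}\one_{U_{v\gamma(\rho)}}(y_{v\gamma(\rho)})\ \Big|\ \xi\Big)\ge H(\xi).
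\end{equation}
Let $J\colon\cN\to[0,1]$ be any measurable function vanishing off $\cN_Q$. Define $J_\rho(\xi)=J(\xi/\rho)$ on $\cN_{\rho Q}$ and $J_\rho=0$ elsewhere, and put
\[
c_J(b)=\int\prod_\rho J_\rho\big(\xi+(\rho-1)b\big)\,dm(\xi)\qquad(b\in Q\Z),
\]
with $c_J(b)=0$ for other $b$. The integers $(\rho-1)Q/q$ are distinct, and $(\cN_q,+q)$ is isomorphic to $(\cN,+1)$. So Lemma~\ref{l:universal} and \eqref{e:key} show that $c\ge c_H$ up to a null sequence. Moreover, $|c_H(b)-c_J(b)|\le k^2\|H-J\|_{L^1(m)}$ for every $b$.

\smallskip
\emph{Positivity.} Let $0<\varepsilon<\alpha/2$, and choose a continuous $J$ as above with $\|H-J\|_{L^1(m)}\le\varepsilon$. Unique ergodicity gives
\begin{equation}\label{e:approx}
\int H\varphi\,dm\ge\lim_{N\to\infty}\frac1N\sum_{b=1}^NJ(b)c(b)-\varepsilon
\ge\limsup_{N\to\infty}\frac1N\sum_{b=1}^NJ(b)c_J(b)-(k^2+1)\varepsilon.
\end{equation}
View $J$ as a sequence on $\Z$, extended by zero to $\Q$. Then $J(b)c_J(b)$ is the mean over $x\in\N$ of
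\[
\Theta(b,x)=J(b)\prod_\rho J\Big(b+\frac{x-b}{\rho}\Big).
\]
This function vanishes unless $b\in Q\Z$, and $\Theta(Qn,x)$ has the form considered in (F1). Averaging first in $x$ and then in $b$ amounts to averaging over a F\o lner sequence of rectangles. So the last $\limsup$ in \eqref{e:approx} equals the limit of the averages of $\Theta$ over the squares $[1,N]^2$.

The set $\{n\in\N\colon J(n)>\alpha/4\}$ has lower density at least $\alpha/4$. By Szemer\'edi's theorem in the form due to Varnavides \cite{Sze,Var}, for large $N$ it contains at least $\kappa N^2$ progressions $b,b+h,\dots,b+k!\,h$ in $[1,N]$ with $h\ge1$. Here $\kappa>0$ depends only on $\alpha$ and $k$. Each $k!/\rho$ is an integer between $1$ and $k!$, so every such progression gives $\Theta(b,b+k!\,h)\ge(\alpha/4)^{k^2}$. Therefore
\[
\int H\varphi\,dm\ge\kappa(\alpha/4)^{k^2}-(k^2+1)\varepsilon.
\]
Letting $\varepsilon\to0$ completes the proof.
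\end{proof}

\section{Examples for optimality}\label{s:examples}

In this section we prove Theorem~\ref{t:negative}. We only use chains with $z_0=1$. Let $\Lambda\subset\Q_{>0}$ be the group generated by the primes up to $k$.

\subsection{From finite groups to sets of integers}

Let $G$ be a finite group, $K$ a normal subgroup with $G/K$ abelian, and $\chi\colon\Lambda\to G/K$ a homomorphism. A \emph{$\chi$-lift} is a map $\gamma\colon\cR\to G$ such that $\gamma(\rho)$ lies in the coset $\chi(\rho)$ for all $\rho$. We define $\gamma(\bz)$ by \eqref{e:product}.

Let $\cC$ be a nonempty family of chains with $z_0=1$. We say that $E\subset K$ \emph{blocks} $\cC$ if $E$ meets every subset of $K$ of the form $\{g\gamma(\bz)g'\colon\bz\in\cC\}$, where $\gamma$ is a $\chi$-lift and $g,g'\in G$.

\begin{proposition}\label{p:construction}
Suppose that $E$ blocks $\cC$, and let $\varepsilon>0$. There is a set $A\subset\N$ of natural density greater than $1-|E|/|K|-\varepsilon$ for which no infinite $B\subset\N$ and $t\in\Z$ satisfy $\bz[B]+t\subset A$ for all $\bz\in\cC$.
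\end{proposition}

\begin{proof}
\emph{A cocycle.} Fix a prime $P>k$. The countable solvable group
\[
\Aff=\{x\mapsto\rho x+h\colon\rho\in\Lambda,\ h\in\Z[1/k!]\}
\]
acts on the $P$-adic integers $\Z_P$ and preserves the Haar measure $\mu$. The action is free outside a countable set. By the theorem of Ornstein and Weiss \cite{OW}, there is an invariant conull Borel set $X_0$ on which the action is free and has the same orbits as a single Borel bijection $R$.

We claim that there is a Borel function $\beta(x,y)\in G$, defined for $x,y\in X_0$ in the same orbit, such that
\begin{equation}\label{e:cocycle}
\beta(x,y)\beta(y,z)=\beta(x,z),\qquad\beta(x,\rho x+h)\in\chi(\rho)^{-1}.
\end{equation}
Indeed, if $Rx=\rho x+h$, let $\beta(x,Rx)$ be a fixed representative of the coset $\chi(\rho)^{-1}$. Since $R$ has no periodic points, the first identity extends $\beta$ uniquely to whole orbits. The second condition then holds because the action is free and $G/K$ is abelian.

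By Lusin's theorem there is a compact set $C\subset X_0$ with $\mu(C)>1-\varepsilon$, on which all the countably many maps $x\mapsto\beta(\phi x,\psi x)$, with $\phi,\psi\in\Aff$, are continuous. These maps are then also continuous on every integer translate of $C$. Removing a small set in order to control countably many shifts at once is the idea behind Straus's example; see \cite[Section 2.1]{KMRR-P}.

\smallskip
\emph{The set.} Apply the ergodic theorem to $x\mapsto x+1$ on $X_0$ and to the skew product $(x,g)\mapsto(x+1,g\beta(x,x+1))$ on $X_0\times K$. After averaging over $g\in K$, we find for every $i\in\N$ elements $x_i\in X_0\cap P^i\Z_P$ and $g_i\in K$ such that
\[
A_i=\{n\in\N\colon x_i+n\in C,\ g_i\beta(x_i,x_i+n)\notin E\}
\]
has natural density $d_i\ge\mu(C)(1-|E|/|K|)$. Passing to a subsequence, assume that $d_i$ converges. If $M_1<M_2<\cdots$ increases fast enough, then
\[
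A=\bigcup_iA_i\cap[M_i+i,\,M_{i+1}-i]
\]
has natural density $\lim_id_i$. For $M_i\le n<M_{i+1}$, write $x(n)=x_i+n$ and $f(n)=g_i\beta(x_i,x_i+n)\in K$. Every $n\in A$ satisfies $x(n)\in C$ and $f(n)\notin E$. Also, for fixed $h\in\Z$ and all large $n\in A$,
\begin{equation}\label{e:increment}
f(n+h)=f(n)\,\beta(x(n),x(n)+h).
\end{equation}

\smallskip
\emph{There is no configuration.} Suppose that $B$ is infinite and $\bz[B]+t\subset A$ for all $\bz\in\cC$. All limits below are taken along one nonprincipal ultrafilter on $B$. Let $w=\lim_bb\in\Z_P$.

Fixing all variables but the largest in one of the patterns, we find $h_0\in\Z$ such that $b+h_0\in A$ for all large $b\in B$. Since $x_i\to0$, the points $x(b+h_0)\in C$ converge to $w+h_0$. Hence $w+h_0\in C$, and so $w\in X_0$. By \eqref{e:increment} and continuity on $C$, there is $g\in K$ such that
\begin{equation}\label{e:first}
\lim_bf(b+h)=g\,\beta(w,w+h)\qquad\text{for every }h\in\Z.
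\end{equation}
Define
\[
\gamma(\rho)=\Big(\lim_b\beta\big(w,w+(\rho-1)b\big)\Big)\beta(\rho w,w)\qquad(\rho\in\cR).
\]
By \eqref{e:cocycle}, $\gamma$ is a $\chi$-lift.

Let $(z,z')=(z_{l-1},z_l)$ be a step of some $\bz\in\cC$. Put $\rho=z'/z$ and $y_b=zw+(z'-z)b$. In the pattern $\bz$, fix $b_{l+1},\dots,b_r$, let $b_l=b$, and take limits of $x(\cdot)$ successively in $b_0,\dots,b_{l-1}$. This shows that, for all large $b\in B$, the points $y_b$ lie in one integer translate of $C$. So does their limit $z'w$. Now $y_b/z=w+(\rho-1)b$, and for $h\in\Z$ we have
\[
\beta(zw,y_b+h)=\beta(zw,w)\,\beta(w,y_b/z)\,\beta(y_b/z,y_b)\,\beta(y_b,y_b+h).
\]
By continuity, the last two factors converge to $\beta(\rho w,z'w)$ and $\beta(z'w,z'w+h)$. The second factor converges to $\gamma(\rho)\beta(w,\rho w)$. Therefore
\begin{equation}\label{e:step}
\lim_b\beta\big(zw,\,zw+(z'-z)b+h\big)=\beta(zw,w)\,\gamma(z'/z)\,\beta(w,z'w)\,\beta(z'w,z'w+h).
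\end{equation}

Apply \eqref{e:first} once and then \eqref{e:step} for each step. The products telescope, and we obtain
\[
\lim_{b_r}\cdots\lim_{b_0}f\Big(b_0+\sum_{l=1}^r(z_l-z_{l-1})b_l+t\Big)=g\,\gamma(\bz)\,\beta(w,kw+t)
\]
for every $\bz\in\cC$. The left side belongs to $K\setminus E$. This contradicts the assumption that $E$ blocks $\cC$.
\end{proof}

\begin{remark}\label{r:Her}
Take $k=6$, let $G=\{\pm1,\pm\mathbf i,\pm\mathbf j,\pm\mathbf k\}$ be the quaternion group, and let $K=\{\pm1\}$. Put $\chi(2)=\mathbf iK$, $\chi(3)=\mathbf jK$ and $\chi(5)=K$. Every $\chi$-lift satisfies $\gamma(2)\gamma(3)=-\gamma(3)\gamma(2)$, so $E=\{-1\}$ blocks $\{(1,2,6),(1,3,6)\}$. Hence there are sets of density greater than $1/2-\varepsilon$ that contain no shift of
\[
\{b_0+b_1+4b_2,\ b_0+2b_1+3b_2\colon b_0>b_1>b_2\text{ in }B\}
\]
with $B$ infinite. By Theorem~\ref{t:criterion}, $1/2$ is the exact lower density threshold for this pattern.

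These two forms satisfy the hypotheses of \cite[Theorem 1.3]{Her}, according to which positive density would suffice. So that theorem does not hold in its stated generality. In the proof of \cite[Proposition 5.2]{Her}, a seminorm estimate that requires distinct exponents is applied to exponents proportional to $(z'-z)/z$. Here these coincide, for example for the steps $(1,2)$ and $(3,6)$.
\end{remark}

\subsection{A finite group with uniform growth}

Let $G_0=\UT_4(\FF_2)$ be the group of upper unitriangular $4\times4$ matrices over $\FF_2$. Let $K_0$ be the subgroup of matrices with zero superdiagonal. The entries $(\kappa_{13},\kappa_{24},\kappa_{14})$ identify $K_0$ with $\FF_2^3$, and the superdiagonal identifies $G_0/K_0$ with $\FF_2^3$. This quotient acts on $K_0$ by conjugation, and $(0,0,1)$ acts by adding $\kappa_{13}$ to $\kappa_{14}$.

The next lemma uses the girth argument of Margulis \cite{Mar}.

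\begin{lemma}\label{l:group}
For large $k$ there are a finite group $G$ with $\log|G|\le k^{70}$ and a surjective homomorphism $G\to G_0$ with the following property. Let $K$ be the preimage of $K_0$. If $h,h'\in K$ have linearly independent images in $K_0$, then
\[
|X\cup Xh\cup Xh'|\ge\tfrac54|X|\qquad\text{for all }X\subset K\text{ with }|X|<4^k.
\]
\end{lemma}

\begin{proof}
Map the free group $F_3$ of rank $3$ onto $G_0$, and let $N$ be the preimage of $K_0$. It has index $8$, so it is free of rank $17$. Let $H$ be the kernel of $\GL_2(\Z/2^{7k}\Z)\to\GL_2(\Z/2\Z)$, which is a $2$-group. Let $N_*$ be the intersection of the kernels of all homomorphisms $N\to H$. This subgroup is preserved by all endomorphisms of $N$, so it is normal in $F_3$.

Put $G=F_3/N_*$ and $K=N/N_*$. Then $K$ is a finite $2$-group. Since $H$ has an element of order $2$, we have $N_*\subset N^2[N,N]$. Hence $G$ maps onto $G_0$, the preimage of $K_0$ is $K$, and the Frattini quotient of $K$ is $\FF_2^{17}$.

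An element of $K$ is determined by its word map $H^{17}\to H$. Write the arguments of this map as $I+2X_i$, with inverses $\sum_{d<7k}(-2X_i)^d$. The word map is then a $2\times2$ matrix of polynomials over $\Z/2^{7k}\Z$ in the $68$ entries of the $X_i$. Coefficients in degree $d$ are divisible by $2^d$, so these polynomials have degree less than $7k$. Thus $\log_2|K|\le28k(7k)^{68}$, which gives the bound on $|G|$.

Let $h,h'$ be as in the statement. They are independent in the Frattini quotient, so they are the first two members of a generating $17$-tuple of $K$. Sending the free generators of $N$ to this tuple defines a surjective endomorphism of $K$, which must be an automorphism. Since every homomorphism $N\to H$ factors through $K$, it follows that some homomorphism $K\to H$ satisfies
\[
h\mapsto\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad h'\mapsto\begin{pmatrix}1&0\\2&1\end{pmatrix}.
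\]
Over $\Z$ these two matrices generate a free group. A word of length at most $4k$ in them has entries of modulus at most $3^{4k}<2^{7k}-1$. So no nontrivial reduced word of length at most $4k$ in $h,h'$ equals the identity.

Suppose that $|X\cup Xh\cup Xh'|<\frac54|X|$. Join $x\in X$ to $xh$ and to $xh'$ whenever these lie in $X$. The resulting graph has more than $\frac32|X|$ edges and girth greater than $4k$. By the Moore bound for irregular graphs \cite{AHL}, a graph of average degree at least $3$ and girth at least $2r$ has at least $2^r$ vertices. Hence $|X|\ge4^k$.
\end{proof}

\subsection{Every lift has many products}

Let $G$ and $K$ be as in Lemma~\ref{l:group}, and identify $G/K$ with $\FF_2^3$. Write $L=\log k$. All implied constants are absolute.

\begin{proposition}\label{p:many}
There is a constant $c>0$ with the following property. For large $k$, some homomorphism $\chi\colon\Lambda\to G/K$ is such that, for every $\chi$-lift, the chains with $z_0=1$ have at least $\exp(ck/L^{24})$ distinct products.
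\end{proposition}

\begin{proof}
\emph{Step 1: the choice of $\chi$.} Put
\[
D=L^4,\qquad\eta=4D^5/k,\qquad M=\lfloor1/\eta\rfloor,\qquad a=\eta^{-1}\log D,\qquad n=\lceil3L\rceil.
\]
Choose disjoint sets $\cP_1,\cP_2,\cP_3$ of primes in $(D/2,D]$, with $|\cP_1|=|\cP_2|=n$ and $|\cP_3|=r:=\lceil L^{7/2}\rceil$. For each of these primes put $a_p=\lfloor\eta^{-1}\log p\rfloor$. Then $1\le a_p\le a\le k$.

Since $2^n>nk+1$, two distinct subsets of $\cP_1$ have the same sum of the $a_p$. So some nonempty sum of terms $\pm a_p$, over distinct $p\in\cP_1$, is zero. Order the terms by adding a negative one whenever the partial sum is positive, and a positive one otherwise. This gives a closed walk
\[
0=\alpha_0,\alpha_1,\dots,\alpha_{n_1}=0,\qquad 1\le n_1\le n,\quad|\alpha_i|\le a,
\]
whose increments are $\pm a_p$ for distinct $p\in\cP_1$. In the same way, $\cP_2$ gives a closed walk $\alpha'_0,\dots,\alpha'_{n_2}$. Let $p_1$ and $p_2$ be primes used in the first and the second walk respectively.

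Next, choose signs $\epsilon_p=\pm1$ for $p\in\cP_3$ such that
\begin{equation}\label{e:signs}
\sup_{\vartheta\in[0,1]}\Big|\sum_{p\in\cP_3}\epsilon_pe^{2\pi ia_p\vartheta}\Big|^2\ll rL.
\end{equation}
This is the Salem--Zygmund bound. It follows by applying Hoeffding's inequality, with random signs, at $k^2$ equally spaced values of $\vartheta$.

Define $\chi(p_1)=(1,0,0)$ and $\chi(p_2)=(0,1,0)$. Put $\chi(p)=(0,0,1)$ if $p\in\cP_3$ and $\epsilon_p=-1$, and put $\chi(p)=0$ for all other primes.

\smallskip
\emph{Step 2: defects.} Fix a $\chi$-lift $\gamma$. Put $\pi(1)=1$ and $\pi(x+1)=\pi(x)\gamma((x+1)/x)$, so that $\pi(x)\in\chi(x)$. The \emph{defect} of a pair $x<x'\le k$ is
\[
\partial(x,x')=\pi(x)\gamma(x'/x)\pi(x')^{-1}\in K.
\]
We have $\partial(x,x+1)=1$, and every chain with $z_0=1$ satisfies
\begin{equation}\label{e:defects}
\gamma(\bz)=\partial(z_0,z_1)\,\partial(z_1,z_2)\cdots\pi(k).
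\end{equation}
For an interval $I\subset[1,k]$, let $W(I)\subset K_0$ be the subspace spanned by the images of the defects of pairs in $I$. Call $I$ \emph{flat} if $\kappa_{13}=0$ for all $\kappa\in W(I)$. Let $g\mapsto\bar g$ be the homomorphism $G\to\UT_3(\FF_2)$ that takes the upper left block of the image in $G_0$.

Suppose that $pI\subset I'$ for a prime $p$ and intervals $I,I'\subset[1,k]$. Put $u(x)=\pi(px)\pi(x)^{-1}\in\chi(p)$. Because $\gamma$ depends only on ratios,
\[
\partial(px,px')=u(x)\,\partial(x,x')\,u(x')^{-1}.
\]
Taking $x'=x+1$ shows that $u(x)u(x+1)^{-1}$ is the defect of a pair in $I'$. Hence the image of $u(x)u(x')^{-1}$ lies in $W(I')$ for all $x,x'\in I$. This has two consequences.
\begin{enumerate}[(a)]
\item If $I'$ is flat, then $\overline{u(x)}$ is constant for $x\in I$.
\item $W(I')$ contains the conjugate of $W(I)$ by $\chi(p)$.
\end{enumerate}

For $j\in\Z$ and $1\le\ell\le4$, let $I_j^\ell=\N\cap[e^{\eta j},e^{\eta(j+\ell)}]$. Then $pI_j^\ell\subset I_{j+a_p}^{\ell+1}$ for $\ell\le3$. Put $j_0=\lfloor\eta^{-1}\log(k/3D^3)\rfloor$. We only use indices $j$ with $j_0+1-2a\le j\le j_0+M+3a$. For these, $I_j^4\subset[1,k]$, and $I_j^1$ is nonempty because $\eta e^{\eta j}\ge4/3$.

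\smallskip
\emph{Step 3: many intervals are not flat.} Let $j_0<j\le j_0+M$. We claim that $I^3_{j+\alpha_i+\alpha'_{i'}}$ fails to be flat for some $0\le i\le n_1$ and $0\le i'\le n_2$.

Suppose otherwise. Consider the rectangular grid of points $(i,i')$, and give $(i,i')$ the \emph{height} $j+\alpha_i+\alpha'_{i'}$. Each edge of the grid joins heights $y$ and $y+a_p$, where $p$ is the prime used in the corresponding increment. Orient the edge upwards, and label it by
\[
u_p(y)=\overline{\pi(px)\pi(x)^{-1}},\qquad x\in I_y^2.
\]
By (a), this label does not depend on $x$.

A square of the grid has heights $y$, $y+a_p$, $y+a_{p'}$ and $y+a_p+a_{p'}$. Choosing $x\in I_y^1$, we get
\[
u_{p'}(y+a_p)\,u_p(y)=\overline{\pi(pp'x)\pi(x)^{-1}}=u_p(y+a_{p'})\,u_{p'}(y).
\]
So the product of the labels around each square is trivial, where we multiply from right to left and invert the labels of edges traversed downwards. The same is then true around the boundary of the grid.

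Both walks are closed, so opposite sides of the grid carry identical labels. Therefore the product along a horizontal side commutes with the product along a vertical side. By the choice of $\chi$, these two elements of $\UT_3(\FF_2)$ have superdiagonals $(1,0)$ and $(0,1)$. Such matrices do not commute, and the claim follows.

Apply the pigeonhole principle to $(i,i')$ and to the four elements $\kappa\in K_0$ with $\kappa_{13}=1$. We obtain one such $\kappa$ and a set $\Sigma$ of indices, contained in $M$ consecutive integers, such that
\begin{equation}\label{e:Sigma}
|\Sigma|\ge\frac{M}{4(n+1)^2}\gg\frac M{L^2},\qquad\kappa\in W(I_j^3)\quad\text{for all }j\in\Sigma.
\end{equation}

\smallskip
\emph{Step 4: many intervals have two independent defects.} Let $f_\pm(j)$ be the number of $p\in\cP_3$ with $\epsilon_p=\pm1$ and $j-a_p\in\Sigma$. The numbers $a_p$ differ from each other by at most $M$, so $f_++f_-$ is supported on at most $2M$ integers. The Cauchy--Schwarz inequality gives the first of the bounds
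\[
\sum_j(f_++f_-)^2\ge\frac{r^2|\Sigma|^2}{2M},\qquad\sum_j(f_+-f_-)^2\ll rL|\Sigma|,
\]
and Parseval's identity with \eqref{e:signs} gives the second. By \eqref{e:Sigma}, the second sum is $O(L^{-1/2})$ times the lower bound for the first. Subtracting, we get $\sum_j4f_+f_-\ge r^2|\Sigma|^2/4M$. Since $4f_+f_-\le r^2$, the number of $j$ with $f_+(j)f_-(j)>0$ is at least
\[
\frac{|\Sigma|^2}{4M}\gg\frac M{L^4}\gg\frac k{L^{24}}.
\]

For each such $j$, property (b) shows that $W(I_j^4)$ contains both $\kappa$ and its conjugate by $(0,0,1)$. These are distinct and nonzero, because $\kappa_{13}=1$. So $\dim W(I_j^4)\ge2$. Keep only the indices in the most popular class modulo $5$. This leaves $m\gg k/L^{24}$ disjoint intervals, which we list in increasing order. The $i$-th of them contains two pairs whose defects $h_i,h_i'$ have linearly independent images in $K_0$.

\smallskip
\emph{Step 5: growth.} Consider the chains that use at most one of the two chosen pairs in each interval as a step, and whose other steps have length $1$. By \eqref{e:defects}, their products form the set $X_m\pi(k)$, where
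\[
X_i=\{1,h_1,h_1'\}\{1,h_2,h_2'\}\cdots\{1,h_i,h_i'\}.
\]
As $|X_i|\le3^k<4^k$ for all $i$, Lemma~\ref{l:group} gives $|X_m|\ge(5/4)^m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:negative}]
Take $G$, $K$ and $\chi$ as above, and let $\cC$ consist of all chains with $z_0=1$. There are at most $|G|^{k^2+2}\le\exp(k^{73})$ sets of the form $\{g\gamma(\bz)g'\colon\bz\in\cC\}$. By Proposition~\ref{p:many}, each has at least $\exp(ck/L^{24})$ elements.

Form $E\subset K$ by including each element independently with probability $\varrho=k^{74}\exp(-ck/L^{24})$. A given one of these sets, if it lies in $K$, is missed with probability at most $\exp(-k^{74})$. Also, $|E|\le2\varrho|K|$ with probability at least $1/2$. Hence some $E$ with $|E|\le2\varrho|K|$ blocks $\cC$.

Proposition~\ref{p:construction} now gives a set $A$ of natural density greater than $1-3\varrho$. It contains no shift of $B^{+k}$ with $B$ infinite, since $\bz[B]\subset B^{+k}$ for all $\bz\in\cC$. Finally, $3\varrho<\exp(-k/L^{25})$ for large $k$.
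\end{proof}

\section{Remarks and questions about further extensions}

Let $1-\delta_k$ be the supremum of the lower densities of the sets that contain no shift of $B^{+k}$ with $B$ infinite. For large $k$ we have proved that
\[
\frac k{(\log k)^{25}}\le\log\frac1{\delta_k}\le\frac k{(\log k)^{1/5}}.
\]
We made no attempt to optimise the two exponents. Both arguments depend on how close to $1$ a product of powers of small primes can be. Proposition~\ref{p:few} uses that short products stay away from $1$, whereas Proposition~\ref{p:many} uses that longer ones come very close to it.

\begin{question}
Is there a constant $c$ such that $\log(1/\delta_k)=k/(\log k)^{c+o(1)}$, and if so, what is its value?
\end{question}

For the two chains in Remark~\ref{r:Her}, Theorem~\ref{t:criterion} and Proposition~\ref{p:construction} match exactly. It is natural to ask whether finite groups always account for the threshold when the chains have a common first term.

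\begin{question}
Let $\cC$ be a family of chains with $z_0=1$, and let $\delta(\cC)$ be the infimum of $|E|/|K|$ over all $G$, $K$, $\chi$ and all sets $E$ that block $\cC$. Does every set of upper Banach density greater than $1-\delta(\cC)$ contain a shift of $\bigcup_{\bz\in\cC}\bz[B]$ for some infinite $B\subset\N$?
\end{question}

\end{document}
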